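\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ot}{\otimes}
\newcommand{\ott}{\otimes_{\tau}}
\newcommand{\otc}{\otimes_{\rm c}}
\newcommand{\ots}{\otimes_{\rm s}}
\newcommand{\omin}{\otimes_{\min}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\sca}[1]{\left\langle#1\right\rangle}

\begin{document}

\title{Associative tensor products of operator systems}
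\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the minimal and the maximal tensor products are the only associative functorial tensor products of finite dimensional operator systems. In particular, the commuting tensor product is not associative, which settles a problem left open since its introduction. The three injective tensor products of Kavruk, Paulsen, Todorov and Tomforde also fail to be associative, and the spatial tensor product is the only associative injective tensor product functor for unital C*-algebras. Our test object is the unitised symmetrisation of $\ell^1_n$, in the sense of Eleftherakis, Kakariadis and Todorov.

We further determine when brackets can be moved in a commuting tensor product. A fixed middle factor allows this for all choices of the other two precisely when it is a C*-system, and a fixed outer factor does so precisely when it is nuclear.
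\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the structure theory of operator systems is expressed through tensor products. A. Kavruk, V. Paulsen, I. Todorov and M. Tomforde \cite{kptt} introduced the functorial tensor products
\[
\min \ \leq\ {\rm e}\ \leq\ {\rm el},\,{\rm er}\ \leq\ {\rm c}\ \leq\ \max,
\]
and they showed in \cite{kptt2} that exactness, the local lifting property and related notions amount to coincidences between pairs of them. The commuting tensor product ${\rm c}$ is universal for pairs of unital completely positive maps with commuting ranges. It extends the maximal tensor product of C*-algebras, and it underlies the commuting operator model for quantum correlations.

In order to work with three or more factors one needs associativity. This holds for $\min$ and $\max$ by \cite{kptt}. Whether it holds for ${\rm c}$ has remained unknown; the problem is recorded as open in the recent work of R. Araiza, L. Kroell, T. Russell and T. Sinclair \cite{akrs}. Neighbouring categories give conflicting indications. The maximal C*-tensor product is associative. Its operator space analogue, due to T. Oikhberg and G. Pisier, is not, by an observation of C. Le Merdy (see \cite{oip}). On the other hand, operator spaces do carry an associative tensor product strictly between the extreme ones, namely the Haagerup tensor product.

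We answer the question for ${\rm c}$ by classifying the associative tensor products. Our test object is defined through the \emph{symmetrisation} $\cl E^*\ots\cl S\ots\cl E$ of G. Eleftherakis, E. Kakariadis and I. Todorov \cite{ekt}, which was designed for Morita theory and is universal for expressions of the form $\gamma(y)^*\phi(s)\gamma(x)$. If $\dim\cl E=n$, then the matrix cones of $\cl E^*\ots\cl E$ are those of $M_n$, whereas its norm remembers the complete contractions of $\cl E$. We take $\cl E=\ell^1_n$. In the injective case, the cones let us replace $t$ by an element of the form $x^*\odot t\odot x$ without losing positivity. The norm lets us choose $x$ so that each finite dimensional representation sees, up to a small error, only finitely many matrix coordinates of $t$.

\medskip

The central result of the paper is the following dichotomy.

\medskip\noindent
{\bf Theorem A.} \emph{(Theorem \ref{t_main}, Corollary \ref{c_all})
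The only associative functorial tensor products of finite dimensional operator systems are $\min$ and $\max$. An associative functorial tensor product of arbitrary operator systems either equals $\min$, or agrees with $\max$ whenever one of the factors is finite dimensional.}
\medskip

Thus operator systems have no counterpart of the Haagerup tensor product. Since ${\rm c}$ and $\max$ differ in finite dimensions \cite{fkpt}, we obtain the next statement.

\medskip\noindent
{\bf Theorem B.} \emph{(Corollaries \ref{c_four} and \ref{c_cstar})
None of ${\rm c}$, ${\rm el}$, ${\rm er}$ and ${\rm e}$ is associative. The spatial tensor product is the only associative injective tensor product functor for unital C*-algebras.}
\medskip

The second assertion contrasts with the work of N. Ozawa and G. Pisier \cite{ozp}, who produced uncountably many injective functors. For ${\rm c}$ we also give an elementary example, in which the norms of the two bracketings differ by an arbitrarily large factor (Example \ref{e_gap}).

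It is then natural to ask which factors do permit a change of brackets. Following E. Kirchberg and S. Wassermann \cite{kw}, we call $\cl T$ a \emph{C*-system} if its bidual is unitally completely order isomorphic to a C*-algebra.

\medskip\noindent
{\bf Theorem C.} \emph{(Theorems \ref{t_middle} and \ref{t_outer})
Consider the identity
\begin{equation}\label{eq_ass}
(\cl S\otc\cl T)\otc\cl R=\cl S\otc(\cl T\otc\cl R).
\end{equation}
\begin{enumerate}
\item For fixed $\cl T$, it holds for all $\cl S$ and $\cl R$ if and only if $\cl T$ is a C*-system.
\item For fixed $\cl R$, it holds for all $\cl S$ and $\cl T$ if and only if $\cl R$ is nuclear.
\end{enumerate}}
\medskip

The positive part of Theorem C rests on the factorisation of completely positive trilinear maps from \cite{ekt}. Item (i) should be compared with A. Kavruk's description of C*-systems as the $({\rm c},\max)$-nuclear operator systems \cite{kav2}.

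Several further ideas come from earlier work. Our test object is a variant, with contractions in place of unitaries, of a matrix quotient studied by D. Farenick and V. Paulsen \cite{fp}, and Lemma \ref{l_lift} is a form of the lifting property for such quotients \cite{kav}. Pairing a sequence of matrix unitaries with its conjugate goes back to S. Wassermann \cite{was} and to M. Junge and G. Pisier \cite{jp}. The use of free unitaries in Example \ref{e_gap} follows U. Haagerup \cite{haa}.

\medskip

The paper is arranged as follows. Section \ref{s_prel} fixes notation and states the results we quote. In Section \ref{s_sym} we study the symmetrisation of $\ell^1_n$. Theorems A and B are proved in Section \ref{s_class}. Section \ref{s_comm}, which is independent of Sections \ref{s_sym} and \ref{s_class}, treats the commuting tensor product.

\section{Preliminaries}\label{s_prel}

We refer to \cite{pa} for the general theory. We abbreviate ``(unital) completely positive'' to ``(u.)c.p.'', and write $\odot$ for the algebraic tensor product and $\cl S_h$ for the hermitian part of $\cl S$.

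\subsection{Tensor products and duals}

A \emph{tensor product} $\tau$ assigns to each pair of operator systems an operator system structure $\cl S\ott\cl T$ on $\cl S\odot\cl T$, with unit $1\ot1$, whose matrix cones contain those of $\cl S\omax\cl T$ and are contained in those of $\cl S\omin\cl T$ \cite{kptt}. We write $\sigma\leq\tau$ if the cones of $\tau$ are contained in those of $\sigma$. We say that $\tau$ is:
\begin{itemize}
\item \emph{functorial} if tensor products of u.c.p. maps are u.c.p.;
\item \emph{associative} if $(\cl S\ott\cl T)\ott\cl R=\cl S\ott(\cl T\ott\cl R)$ for all $\cl S,\cl T,\cl R$;
\item \emph{left injective} if $\cl S_0\ott\cl T\to\cl S_1\ott\cl T$ is a complete order embedding whenever $\cl S_0\subseteq\cl S_1$.
\end{itemize}
Right injectivity is defined similarly, and \emph{injective} means left and right injective. We use the same terms for tensor products defined only on finite dimensional operator systems; all quantifiers are then restricted accordingly.

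An element of $M_n(\cl S\otc\cl T)$ is positive if its image under the map $\phi\cdot\psi\colon s\ot t\mapsto\phi(s)\psi(t)$ is positive, for all u.c.p. maps $\phi,\psi$ into some $\cl B(H)$ with commuting ranges. The system $\cl S\ot_{\rm e}\cl T$ inherits its structure from the maximal tensor product of the injective envelopes.

The dual $\cl S^\dd$ of a finite dimensional operator system is an operator system, with any faithful state as its unit \cite{ce}; the cone $M_n(\cl S^\dd)^+$ consists of the c.p. maps $\cl S\to M_n$. A finite dimensional C*-algebra is completely order isomorphic to its dual. We will use the following facts from \cite{kptt,kptt2,fp}.
\begin{itemize}
\item[(F1)] Both $\min$ and $\max$ are functorial for c.p. maps, and $\min$ is injective. They extend the corresponding C*-tensor products, and they agree if one factor is a finite dimensional C*-algebra.
\item[(F2)] An element $u$ of $\cl S\omin\cl T$ is positive if and only if $(\id\ot\pi)(u)\geq0$ for all u.c.p. maps $\pi\colon\cl T\to M_m$, $m\in\bb N$.
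\item[(F3)] If $\dim\cl T<\infty$, then positive elements of $\cl S\omin\cl T$ correspond to c.p. maps $\cl T^\dd\to\cl S$, and positive functionals on $\cl S\omax\cl T$ correspond to c.p. maps $\cl S\to\cl T^\dd$.
\item[(F4)] In finite dimensions, $(\cl S\omin\cl T)^\dd=\cl S^\dd\omax\cl T^\dd$ and $(\cl S\omax\cl T)^\dd=\cl S^\dd\omin\cl T^\dd$.
\end{itemize}
The identity $2(a\ot b-x\ot y)=(a+x)\ot(b-y)+(a-x)\ot(b+y)$ yields two more.
\begin{itemize}
\item[(F5)] If $s\in\cl S_h$ and $t\in\cl T_h$, then $s\ot t\geq-\|s\|\|t\|1$ in $\cl S\omax\cl T$.
\item[(F6)] If $f,g$ are hermitian functionals on $\cl S$ with $-g\leq f\leq g$, and $y\in\cl T_h$, then the map $\|y\|g(\cdot)1-f(\cdot)y\colon\cl S\to\cl T$ is c.p.
\end{itemize}

\begin{lemma}\label{l_cp}
Let $\tau$ be an associative functorial tensor product. Then
\begin{equation}\label{eq_mat}
M_n(\cl S)\ott\cl T=M_n(\cl S\ott\cl T)=\cl S\ott M_n(\cl T),
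\end{equation}
and tensor products of c.p. maps are c.p. with respect to $\tau$.
\end{lemma}

\begin{proof}
By (F1), $M_n\ott\cl V=M_n(\cl V)=\cl V\ott M_n$ for every $\cl V$, so associativity gives (\ref{eq_mat}). Let $\phi\colon\cl T\to\cl T'$ be c.p. with $\phi(1)\leq1$, and let $f$ be a state on $\cl T$. The map
\[
\Phi\colon M_2(\cl T)\to\cl T';\ (t_{ij})\mapsto\phi(t_{11})+f(t_{22})(1-\phi(1))
\]
is u.c.p., and $(\id\ot\phi)(u)=(\id\ot\Phi)(u\ot E_{11})$. Thus $\id\ot\phi$ is c.p. by (\ref{eq_mat}). The first variable is treated in the same way.
\end{proof}

By (\ref{eq_mat}), injectivity of such a $\tau$ can be tested at the first matrix level. The lemma also shows that the cones of $\cl S\ott\cl T$ do not depend on the choice of units. For finite dimensional systems we may therefore set
\[
\cl S\ot_{\tau^\dd}\cl T:=(\cl S^\dd\ott\cl T^\dd)^\dd.
\]
This is a tensor product by (F4). It is associative because $\tau$ is, and functorial because adjoints of u.c.p. maps are c.p. By (F4), $\tau^\dd=\min$ if and only if $\tau=\max$ in finite dimensions.

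\subsection{Symmetrisation}

Let $\cl E$ be an operator space with adjoint space $\cl E^*$, and let $\cl S$ be an operator system. A trilinear map $\theta\colon\cl E^*\times\cl S\times\cl E\to\cl B(H)$, extended to matrices by the rule of matrix multiplication, is \emph{completely positive} if $\theta(x^*,s,x)\geq0$ for all $x\in M_{m,n}(\cl E)$ and $s\in M_m(\cl S)^+$. The symmetrisation $\cl E^*\ots\cl S\ots\cl E$ of \cite{ekt} is the completion of $\cl E^*\odot\cl S\odot\cl E$ for the matrix norms and cones induced by the completely contractive maps of this kind. It is a selfadjoint operator space in the sense of W. Werner \cite{wer}, denoted by $\cl E^*\ots\cl E$ when $\cl S=\bb C$.

\begin{theorem}\label{t_ekt}\cite[Theorems A and B]{ekt}
\begin{enumerate}
\item The completely contractive c.p. maps $\cl E^*\ots\cl E\to\cl B(H)$ are precisely the maps $y^*\ot x\mapsto\gamma(y)^*\gamma(x)$, where $\gamma\colon\cl E\to\cl B(H,K)$ is a complete contraction.
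\item A completely bounded completely positive trilinear map has the form $\theta(y^*,s,x)=\gamma(y)^*\phi(s)\gamma(x)$, where $\gamma\colon\cl E\to\cl B(H,K)$ is completely bounded and $\phi\colon\cl S\to\cl B(K)$ is u.c.p.
\end{enumerate}
\end{theorem}

After a compression, we may assume in (ii) that $\gamma(\cl E)H$ has dense span in $K$. A selfadjoint operator space $\cl V$ has a unitisation $\cl V^\#=\cl V\oplus\bb C1$. This is an operator system, and its u.c.p. maps into $\cl B(H)$ are the unital extensions of the completely contractive c.p. maps of $\cl V$ \cite{wer}.

\subsection{Free unitaries}

Let $g_1,\dots,g_n$ be the generators of the free group $\bb F_n$, $n\geq2$, and let $\lambda$ and $\varrho$ be its left and right regular representations. For contractions $a_1,\dots,a_n$ we have \cite[Proposition 1.1]{hap}
\begin{equation}\label{eq_free}
\Big\|\sum_{j=1}^n\lambda(g_j)\ot a_j\Big\|\leq2\sqrt n.
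\end{equation}
By a theorem of U. Haagerup and S. Thorbj{\o}rnsen \cite{ht}, there are unitary matrices $U^{(k)}_1,\dots,U^{(k)}_n\in M_{n_k}$, $k\in\bb N$, such that $\lambda(g_j)\mapsto(U_j^{(k)})_k$ defines a $*$-homomorphism from ${\rm C}^*_r(\bb F_n)$ to $\prod_kM_{n_k}/\bigoplus_kM_{n_k}$. Hence, for contractive rectangular matrices $a_1,\dots,a_n$ of any fixed size,
\begin{equation}\label{eq_ht}
\limsup_{k\to\infty}\Big\|\sum_{j=1}^nU^{(k)}_j\ot a_j\Big\|\leq2\sqrt n.
\end{equation}

\section{The symmetrisation of $\ell^1_n$}\label{s_sym}

Let $\cl E_n$ be $\ell^1_n$ with its maximal operator space structure, and let $e_1,\dots,e_n$ be its canonical basis. A map $\gamma$ on $\cl E_n$ is completely contractive exactly when all $\gamma(e_j)$ are contractions. We set
\[
\cl L_n:=(\cl E_n^*\ots\cl E_n)^\#\quad\text{and}\quad x_{ij}:=e_i^*\ot e_j.
\]
By Theorem \ref{t_ekt}, a unital map $\pi$ on $\cl L_n$ is c.p. if and only if
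\begin{equation}\label{eq_gram}
\pi(x_{ij})=a_i^*a_j\quad\text{for some contractions }a_1,\dots,a_n.
\end{equation}
If $\pi$ is matrix-valued, then the $a_j$ can be taken to be rectangular matrices.

\subsection{The dual}

Consider the operator subsystem
\[
\cl W_n:=\{(T,r)\in M_n\oplus\bb C^n\ :\ T_{ii}+r_i\text{ does not depend on }i\}.
\]

\begin{lemma}\label{l_dual}
The map $f\mapsto\big((f(x_{ij}))_{i,j},(f(1-x_{ii}))_i\big)$ is a complete order isomorphism from $\cl L_n^\dd$ onto $\cl W_n$.
\end{lemma}

\begin{proof}
The map is a linear bijection. We must show that $f\colon\cl L_n\to M_m$ is c.p. if and only if $(f(x_{ij}))_{i,j}\geq0$ and $f(x_{ii})\leq f(1)$ for all $i$. By (\ref{eq_gram}) we have $(x_{ij})_{i,j}\geq0$ and $x_{ii}\leq1$, so the conditions are necessary.

Suppose that they hold, and let $\chi$ be the state that annihilates all $x_{ij}$. It suffices to treat $f+\eps\chi(\cdot)I_m$ for $\eps>0$, so we may assume that $f(1)$ is invertible and, after conjugating, that $f(1)=I_m$. Write $(f(x_{ij}))_{i,j}=(a_i^*a_j)_{i,j}$. Then each $a_i$ is a contraction, and (\ref{eq_gram}) applies.
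\end{proof}

\subsection{Tensor products with $\cl L_n$}

\begin{lemma}\label{l_lift}
Let $\tau$ be a tensor product of finite dimensional operator systems. If $\tau$ is left injective, then $(\cl Y\ott\cl L_n)^+=(\cl Y\omin\cl L_n)^+$ for every $\cl Y$. If $\tau$ is right injective, then $(\cl L_n\ott\cl Y)^+=(\cl L_n\omin\cl Y)^+$ for every $\cl Y$.
\end{lemma}

\begin{proof}
We prove the first claim; the second is symmetric. Let $z\in(\cl Y\omin\cl L_n)^+$ and $\cl Y\subseteq\cl B(H)$. By (F3) and Lemma \ref{l_dual}, $z$ defines a c.p. map $\cl W_n\to\cl Y$. By Arveson's Extension Theorem, it extends to a c.p. map $\Phi\colon\cl D\to\cl B(H)$, where $\cl D:=M_n\oplus\bb C^n$. Put $\cl Y_1:=\cl Y+\Phi(\cl D)$. Then $\Phi$ corresponds to a positive element of $\cl Y_1\omin\cl D^\dd=\cl Y_1\omax\cl D^\dd$. The restriction map $\cl D^\dd\to\cl W_n^\dd=\cl L_n$ is c.p. and carries this element to $z$. Thus $z$ is positive in $\cl Y_1\omax\cl L_n$, hence in $\cl Y_1\ott\cl L_n$, and hence in $\cl Y\ott\cl L_n$.
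\end{proof}

The next lemma is the familiar gap between Tsirelson's bound \cite{tsi} and the Popescu--Rohrlich box \cite{pr}; compare \cite{fkpt}.

\begin{lemma}\label{l_chsh}
There is a positive element of $\cl L_2\otc\cl L_2$ that is not positive in $\cl L_2\omax\cl L_2$.
\end{lemma}

\begin{proof}
The elements $h_i:=2x_{ii}-1$ are hermitian contractions. Set
\[
z:=h_1\ot(h_1+h_2)+h_2\ot(h_1-h_2).
\]
For hermitian contractions $a_i,b_j$ on a Hilbert space,
\[
\|a_1(b_1+b_2)+a_2(b_1-b_2)\|\leq\sqrt2\,\|(b_1+b_2)^2+(b_1-b_2)^2\|^{1/2}\leq2\sqrt2.
\]
Hence $2\sqrt2\cdot1-z$ is positive in $\cl L_2\otc\cl L_2$.

Use the basis $1,h_1,h_2,x_{12},x_{21}$ of $\cl L_2$. Let $F$ be the functional with $F(1\ot1)=1$, $F(h_2\ot h_2)=-1$ and $F(h_i\ot h_j)=1$ for $(i,j)\neq(2,2)$, that vanishes on the remaining basis tensors. Each functional $F(\,\cdot\ot(1\pm h_j))$ is unital, annihilates $x_{12}$ and $x_{21}$, and sends $x_{11},x_{22}$ into $\{0,1\}$. By Lemma \ref{l_dual}, it is a state. The map $\cl L_2\to\cl L_2^\dd=\cl W_2$ induced by $F$ is diagonal, and its entries are the halves of these four states. So it is c.p., and $F$ is a state on $\cl L_2\omax\cl L_2$ by (F3). Finally, $F(z)=4>2\sqrt2$.
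\end{proof}

\section{Classification}\label{s_class}

In this section we prove Theorems A and B. In Subsections \ref{ss_inj} and \ref{ss_non}, $\tau$ is an associative functorial tensor product of finite dimensional operator systems, and all tensor factors are finite dimensional.

\subsection{The injective case}\label{ss_inj}

\begin{theorem}\label{t_inj}
If $\tau$ is injective, then $\tau=\min$.
\end{theorem}

\begin{proof}
Let $u\in(\cl S\omin\cl T)^+$. By (\ref{eq_mat}), it suffices to show that $u$ is positive in $\cl S\ott\cl T$. Write $u=\sum_ls_l\ot t_l$ with $s_l,t_l$ hermitian. Fix $n\geq2$ and put
\[
\eps:=\frac5n\sum_l\|s_l\|\|t_l\|.
\]
Since $n$ is arbitrary, it is enough to prove that $u+\eps1\in(\cl S\ott\cl T)^+$.

Choose u.c.p. maps $\phi_k\colon\cl T\to M_{m_k}$, $k\in\bb N$, whose direct sum is a complete order embedding. Let $U^{(k)}_j$ be as in (\ref{eq_ht}). Inside the C*-algebra $\cl C:=\prod_kM_{m_k}\ot M_{n_k}$ consider
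\[
\phi(t):=(\phi_k(t)\ot I)_k\quad\text{and}\quad U_j:=(I\ot U_j^{(k)})_k.
\]
The maps $e_j\mapsto U_j$ and $\phi$ define a representation of $\cl E_n^*\ots\cl T\ots\cl E_n$, whose range is the finite dimensional operator system
\[
\cl G:={\rm span}\{U_i^*\phi(t)U_j\ :\ t\in\cl T,\ i,j=1,\dots,n\}.
\]
Define
\[
\alpha\colon\cl T\to\cl G\odot\cl L_n;\ t\mapsto\frac1{n^2}\sum_{i,j=1}^nU_i^*\phi(t)U_j\ot x_{ij},
\]
and set $z:=(\id\ot\alpha)(u)+\eps1$.

We claim that $z$ is positive in $(\cl S\ott\cl G)\omin\cl L_n$. Let $\pi\colon\cl L_n\to M_m$ be u.c.p., with $a_1,\dots,a_n$ as in (\ref{eq_gram}). The map $\alpha_\pi:=(\id\ot\pi)\circ\alpha\colon\cl T\to M_m(\cl G)$ is given by
\[
\alpha_\pi(t)=(\phi_k(t)\ot V_k^*V_k)_k,\quad\text{where }V_k:=\frac1n\sum_jU_j^{(k)}\ot a_j.
\]
By (\ref{eq_ht}), there is an $N$ such that $\|V_k\|^2\leq5/n$ for $k>N$. Let $\cl C_N\subseteq\cl C$ be the sum of the first $N$ summands, and put $\cl G_N:=\cl G+\cl C_N$. Write $\alpha_\pi=\alpha'+\alpha''$, where $\alpha'$ consists of the first $N$ coordinates. Both maps take values in $M_m(\cl G_N)$.

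The map $\alpha'$ is c.p., and its range lies in the finite dimensional C*-algebra $M_m(\cl C_N)$. By (F1), $(\id\ot\alpha')(u)$ is positive in $\cl S\omax M_m(\cl C_N)$, and so in $\cl S\omax M_m(\cl G_N)$. Since $\|\alpha''\|\leq5/n$, (F5) gives $(\id\ot\alpha'')(u)\geq-\eps1$ in the latter system. Therefore
\[
(\id\ot\pi)(z)=(\id\ot\alpha_\pi)(u)+\eps1\in M_m(\cl S\ott\cl G_N)^+.
\]
By right injectivity, this element is positive in $M_m(\cl S\ott\cl G)$. The claim now follows from (F2).

By Lemma \ref{l_lift} and associativity, $z$ is positive in
\[
(\cl S\ott\cl G)\ott\cl L_n=\cl S\ott(\cl G\ott\cl L_n).
\]
It remains to recover $u$. Let $\pi_k\colon\cl L_n\to M_{n_k}$ be the u.c.p. map associated by (\ref{eq_gram}) with the entrywise conjugates $a_j=\overline{U_j^{(k)}}$. Let $\omega_k$ be the state of $M_{n_k}\ot M_{n_k}$ given by the vector $n_k^{-1/2}\sum_i\delta_i\ot\delta_i$; this vector is fixed by $U\ot\overline U$ for every unitary $U$. Writing ${\rm pr}_k$ for the $k$-th coordinate map of $\cl C$, we obtain u.c.p. maps
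\[
\beta_k:=(\id\ot\omega_k)\circ({\rm pr}_k\ot\pi_k)\colon\cl G\ott\cl L_n\to M_{m_k}
\]
with $\beta_k\circ\alpha=\phi_k$. Identify $\cl T$ with its image in $\prod_kM_{m_k}$. The range of $\beta:=(\beta_k)_k$ is a finite dimensional operator system $\cl T_1\supseteq\cl T$, and
\[
u+\eps1=(\id\ot\beta)(z)\in(\cl S\ott\cl T_1)^+.
\]
A final use of right injectivity gives $u+\eps1\in(\cl S\ott\cl T)^+$.
\end{proof}

\subsection{The non-injective case}\label{ss_non}

We now show that a single failure of injectivity can be iterated so as to split every quotient map approximately. For a positive functional $F$ on $\cl R\ott\cl X$, consider the selfadjoint subspace
\[
N(F):=\{x\in\cl X\ :\ F(r\ot x)=0\text{ for all }r\in\cl R\}.
\]

\begin{lemma}\label{l_shrink}
Suppose that $\tau$ is not left injective. Then there is a constant $\kappa\in(0,1)$ with the following property. For all $\cl R,\cl X$ and every positive functional $F$ on $\cl R\ott\cl X$, there exist a finite dimensional operator system $\cl X'$, a positive functional $F'$ on $\cl R\ott\cl X'$ and a c.p. map $\Lambda\colon\cl X\to\cl X'$ such that:
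\begin{enumerate}
\item $F'(r\ot\Lambda(x))=F(r\ot x)$ and $F'(r\ot1)=F(r\ot1)$ for $r\in\cl R$, $x\in\cl X$;
\item $\|\Lambda(j)\|\leq\kappa\|j\|$ for every hermitian $j\in N(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption and (\ref{eq_mat}), there are systems $\cl S_0\subseteq\cl S_1$ and $\cl U$, and a hermitian $v\in\cl S_0\ott\cl U$ that is positive in $\cl S_1\ott\cl U$ but not in $\cl S_0\ott\cl U$. Let $\omega$ be a state on $\cl S_0\ott\cl U$ minimising the value at $v$, and write $\omega(v)=-a<0$. Let $b$ be the norm of $v$ in $\cl S_0\ott\cl U$, and set
\[
p:=\frac{b1-v}{a+b},\quad\kappa_0:=\frac b{a+b},\quad w:=\kappa_01-p.
\]
Then $0\leq p\leq1$ in $\cl S_0\ott\cl U$ and $\omega(p)=1$, while $w\geq0$ in $\cl S_1\ott\cl U$. Expanding the identity map of $\cl S_1$ in a hermitian basis and using (F6), we find a positive functional $f$ on $\cl S_1$ such that $s\mapsto f(s)1-s$ is c.p. Put
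\[
C:=\|(f\ot\id)(w)\|\quad\text{and}\quad\kappa:=\frac{C+\kappa_0}{C+1}.
\]

Given $F$, define
\[
\cl Z:=\cl X\odot\cl S_0+N(F)\odot\cl S_1\subseteq\cl X\ott\cl S_1\quad\text{and}\quad\cl X':=\cl Z\ott\cl U,
\]
where $\cl Z$ carries the structure of an operator subsystem. By Lemma \ref{l_cp}, the composition
\[
\Theta\colon\cl R\ott\cl Z\longrightarrow(\cl R\ott\cl X)\ott\cl S_1\xrightarrow{F\ot\id}\cl S_1
\]
is c.p. By the definition of $\cl Z$, its range lies in $\cl S_0$. Hence $F':=\omega\circ(\Theta\ot\id)$ is a positive functional on $(\cl R\ott\cl Z)\ott\cl U=\cl R\ott\cl X'$.

The inclusion $\cl X\ott\cl S_0\to\cl Z$ is u.c.p., and thus so is the inclusion
\begin{equation}\label{eq_incl}
\cl X\ott(\cl S_0\ott\cl U)\to\cl X'.
\end{equation}
Therefore $\Lambda(x):=x\ot p$ defines a c.p. map into $\cl X'$. For $y\in\cl S_0\odot\cl U$ we have $F'(r\ot x\ot y)=F(r\ot x)\omega(y)$, and item (i) follows.

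For item (ii), let $j\in N(F)$ be a hermitian contraction, and put $j_\pm:=(1\pm j)/2\geq0$. The map
\[
\gamma(s):=j_+\ot s+j_-\ot(f(s)1-s)=j\ot s+f(s)j_-\ot1,\quad s\in\cl S_1,
\]
is c.p. by the first expression, and takes values in $\cl Z$ by the second. Thus $(\gamma\ot\id)(w)\geq0$ in $\cl X'$, which gives
\[
j\ot p\ \leq\ \kappa_0j\ot1+j_-\ot1\ot(f\ot\id)(w)\ \leq\ (\kappa_0j_++Cj_-)\ot1.
\]
On the other hand, by (\ref{eq_incl}) we have $j\ot p\leq j_+\ot p\leq j_+\ot1$ in $\cl X'$. Adding $C$ times this inequality to the previous one, we get
\[
(1+C)\Lambda(j)\leq(\kappa_0j_++C1)\ot1\leq(\kappa_0+C)1.
\]
The same applies to $-j$, and so $\|\Lambda(j)\|\leq\kappa$.
\end{proof}

\begin{theorem}\label{t_non}
If $\tau$ is not left injective, then $\tau^\dd$ is right injective. If $\tau$ is not right injective, then $\tau^\dd$ is left injective.
\end{theorem}

\begin{proof}
The second claim is the first one for the tensor product obtained from $\tau$ by interchanging the factors. For the first, let $\cl V_0\subseteq\cl V_1$ and $\cl Q$ be operator systems, and let $G\in\cl Q\odot\cl V_0$ be positive in $\cl Q\ot_{\tau^\dd}\cl V_1$. Put $\cl R:=\cl Q^\dd$, $\cl X:=\cl V_1^\dd$ and $\cl T:=\cl V_0^\dd$, and let $q\colon\cl X\to\cl T$ be the restriction map. Viewing $G$ as a functional on $\cl R\odot\cl T$, our assumption says that $F:=G\circ(\id\ot q)$ is positive on $\cl R\ott\cl X$. We have to show that $G$ is positive on $\cl R\ott\cl T$.

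Let $\psi\in\cl T^\dd$ be the unit of $\cl V_0$. Then $g:=\psi\circ q$ is the unit of $\cl X^\dd=\cl V_1$. Choose a selfadjoint linear right inverse $\sigma$ of $q$, and write
\[
\id-\sigma\circ q=\sum_{i=1}^lf_i(\cdot)j_i,
\]
where the $j_i\in\ker q\subseteq N(F)$ are hermitian and $-g\leq f_i\leq g$.

Fix $\eps>0$. By item (i) of Lemma \ref{l_shrink}, $\Lambda$ maps $N(F)$ into $N(F')$, so the estimate in item (ii) can be iterated. After finitely many steps we obtain $\cl X'$, $F'$ and a c.p. map $\Lambda\colon\cl X\to\cl X'$ that satisfy item (i) and $\sum_i\|\Lambda(j_i)\|\leq\eps$. Define
\[
\alpha:=\Lambda\circ\sigma+\eps\psi(\cdot)1\colon\cl T\to\cl X'.
\]
By (F6), the map
\[
\alpha\circ q=\Lambda+\Big(\eps g(\cdot)1-\sum_if_i(\cdot)\Lambda(j_i)\Big)
\]
is c.p. By Arveson's Extension Theorem, $q$ maps $M_m(\cl X)^+$ onto $M_m(\cl T)^+$ for every $m$. Hence $\alpha$ is c.p., and the functional
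\[
F'\circ(\id\ot\alpha)\colon r\ot t\mapsto G(r\ot t)+\eps\psi(t)F(r\ot1)
\]
is positive on $\cl R\ott\cl T$. Letting $\eps\to0$ shows that $G$ is positive.
\end{proof}

\subsection{The dichotomy and its consequences}

\begin{theorem}\label{t_main}
Let $\tau$ be an associative functorial tensor product of finite dimensional operator systems. Then $\tau=\min$ or $\tau=\max$.
\end{theorem}

\begin{proof}
If $\tau$ is injective, then $\tau=\min$ by Theorem \ref{t_inj}. Otherwise, after interchanging the factors if necessary, $\tau$ is not left injective. By Theorem \ref{t_non}, $\tau^\dd$ is right injective. Since $\cl W_2$ is a subsystem of a finite dimensional C*-algebra, (F1) gives $\cl W_2\ot_{\tau^\dd}\cl W_2=\cl W_2\omin\cl W_2$. By Lemma \ref{l_dual} and (F4),
\[
\cl L_2\ott\cl L_2=\cl L_2\omax\cl L_2.
\]
By Lemma \ref{l_chsh}, the positive cone of this system differs from $(\cl L_2\omin\cl L_2)^+$. Lemma \ref{l_lift} thus shows that $\tau$ is not right injective either, and so $\tau^\dd$ is left injective by Theorem \ref{t_non}. Now Theorem \ref{t_inj} applies to $\tau^\dd$ and gives $\tau^\dd=\min$, that is, $\tau=\max$.
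\end{proof}

In particular, no self-dual functorial tensor product is associative.

\begin{corollary}\label{c_all}
Let $\tau$ be an associative functorial tensor product of arbitrary operator systems. Then either $\tau=\min$, or $\cl S\ott\cl T=\cl S\omax\cl T$ whenever $\cl S$ or $\cl T$ is finite dimensional.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t_main} to the restriction of $\tau$. Suppose first that it is $\min$. A positive matrix over $\cl S\omin\cl T$ is positive over $\cl S_0\omin\cl T_0=\cl S_0\ott\cl T_0$ for some finite dimensional subsystems, and hence over $\cl S\ott\cl T$ by functoriality.

Suppose next that it is $\max$, and that $\dim\cl T<\infty$; the other case is symmetric. By (F3), a positive functional on $\cl S\omax\cl T$ has the form ${\rm ev}\circ(\phi\ot\id)$, where $\phi\colon\cl S\to\cl T^\dd$ is c.p. and ${\rm ev}$ is the duality pairing. The latter is positive on $\cl T^\dd\omax\cl T=\cl T^\dd\ott\cl T$. By Lemma \ref{l_cp}, the functional is positive on $\cl S\ott\cl T$. So the two positive cones agree for all $\cl S$, and (\ref{eq_mat}) gives the higher matrix levels.
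\end{proof}

\begin{remark}
In the second case we make no claim about two infinite dimensional factors in general. If every positive element of $\cl S\ott\cl T$ becomes positive in a product of finite dimensional subsystems after adding $\eps1$, for each $\eps>0$, then $\tau=\max$ on all pairs.
\end{remark}

\begin{corollary}\label{c_four}
The only associative functorial tensor product $\tau\leq{\rm c}$ is $\min$. In particular, none of ${\rm c}$, ${\rm el}$, ${\rm er}$ and ${\rm e}$ is associative.
\end{corollary}

\begin{proof}
Lemma \ref{l_chsh} excludes the second case of Corollary \ref{c_all}. The four tensor products lie between ${\rm e}$ and ${\rm c}$. Moreover, $\cl B(\ell^2)\ot_{\rm e}\cl B(\ell^2)=\cl B(\ell^2)\omax\cl B(\ell^2)$ differs from $\cl B(\ell^2)\omin\cl B(\ell^2)$ by the Junge--Pisier Theorem \cite{jp}.
\end{proof}

An \emph{injective tensor product functor} $\nu$ assigns a C*-completion $\cl A\ot_\nu\cl C$ of $\cl A\odot\cl C$ to each pair of unital C*-algebras, so that tensor products of unital $*$-homomorphisms extend to the completions, and are injective when both factors are. It is \emph{associative} if the two bracketings always induce the same norm on a triple algebraic tensor product.

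\begin{corollary}\label{c_cstar}
The spatial tensor product is the only associative injective tensor product functor for unital C*-algebras.
\end{corollary}

\begin{proof}
Let $\nu$ be such a functor, and let $\phi\colon\cl A\to\cl B(H)$ be u.c.p., with Stinespring dilation $\pi$ on $H\oplus H'$. Compressing $\pi\ot\id$ by $P_H\ot1$ gives a c.p. map from $\cl A\ot_\nu\cl C$ into the subalgebra $(\cl B(H)\oplus\cl B(H'))\ot_\nu\cl C$ of $\cl B(H\oplus H')\ot_\nu\cl C$. Composing with the quotient map onto $\cl B(H)\ot_\nu\cl C$ shows that $\phi\ot\id$ is u.c.p. The same holds in the second variable.

Now let $\cl S\subseteq\cl A$ and $\cl T\subseteq\cl C$ be operator systems, and give $\cl S\odot\cl T$ the structure inherited from $\cl A\ot_\nu\cl C$. By the previous paragraph and Arveson's Extension Theorem, this structure is functorial and does not depend on $\cl A$ and $\cl C$. It is therefore injective and associative. By Theorem \ref{t_inj}, it is minimal for all finite dimensional $\cl S$ and $\cl T$, so $\nu$ is the spatial norm.
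\end{proof}

\section{The commuting tensor product}\label{s_comm}

Here we examine identity (\ref{eq_ass}) for individual factors. We begin with a concrete triple for which it fails.

\subsection{An explicit example}

In $M_{n+1}$ put $v_i:=E_{i,n+1}$, $i=1,\dots,n$, and
\[
\cl P_n:={\rm span}\{1,E_{n+1,n+1},v_i,v_i^*\ :\ i=1,\dots,n\}.
\]
The row $(v_1,\dots,v_n)$ is a contraction. We write $\delta_i$ for the canonical basis vectors of $\ell^\infty_n$.

\begin{lemma}\label{l_corner}
Let $\cl N$ be a unital C*-algebra and $u\colon\ell^\infty_n\to\cl N$ be a complete contraction. There is a u.c.p. map $\Theta_u\colon\cl P_n\otc\cl P_n\to M_2(\cl N)$ such that $\Theta_u(v_i\ot v_i^*)=E_{12}\ot u(\delta_i)$ for all $i$.
\end{lemma}

\begin{proof}
Compress $\cl P_n\omin\cl P_n$ to the subspace $(\bb C^n\ot\delta_{n+1})\oplus(\delta_{n+1}\ot\bb C^n)$ of $\bb C^{n+1}\ot\bb C^{n+1}$. The image consists of matrices in $M_2(M_n)$ with scalar diagonal blocks, and $v_i\ot v_j^*$ is sent to $E_{12}\ot E_{ij}$. Compose with the u.c.p. map that \cite[Lemma 8.1]{pa} associates with the complete contraction $x\mapsto u((x_{ii})_i)$ of $M_n$.
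\end{proof}

\begin{example}\label{e_gap}
Let $\cl R_n$ be the operator system spanned by $1$ and the unitaries $\varrho(g_i)^{\pm1}$, and consider
\[
z:=\sum_{i=1}^nv_i\ot v_i^*\ot\varrho(g_i).
\]
In $\cl P_n\otc\cl R_n$ the column $(v_i^*\ot\varrho(g_i))_i$ is a contraction, since a commuting pair maps it to the product of a diagonal contraction and a column contraction. Hence a commuting pair for $\cl P_n$ and $\cl P_n\otc\cl R_n$ maps $z$ to the product of a row contraction and a column contraction, and
\[
\|z\|\leq1\quad\text{in }\cl P_n\otc(\cl P_n\otc\cl R_n).
\]
By (\ref{eq_free}), $u(\delta_i):=\lambda(g_i)/(2\sqrt n)$ defines a complete contraction into ${\rm C}^*_r(\bb F_n)$. The range of $\Theta_u$ commutes with $I_2\ot\cl R_n$. Since every $\lambda(g_i)\varrho(g_i)$ fixes $\delta_e$, we get
\[
\|z\|\geq\frac1{2\sqrt n}\Big\|\sum_i\lambda(g_i)\varrho(g_i)\Big\|=\frac{\sqrt n}2\quad\text{in }(\cl P_n\otc\cl P_n)\otc\cl R_n.
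\]
Thus (\ref{eq_ass}) fails for $n\geq5$.
\end{example}

\subsection{Commuting triples}

Let ${\rm c}(\cl S,\cl T,\cl R)$ be the operator system structure on $\cl S\odot\cl T\odot\cl R$ induced by the products $\phi_1\cdot\phi_2\cdot\phi_3$ of u.c.p. maps with pairwise commuting ranges. The identity map from either side of (\ref{eq_ass}) to ${\rm c}(\cl S,\cl T,\cl R)$ is u.c.p. A suitable direct sum of such products is a complete order embedding. By the theorems of Arveson and Stinespring, every u.c.p. map of ${\rm c}(\cl S,\cl T,\cl R)$ into $\cl B(H)$ is therefore a compression of such a product. Both ${\rm c}$ and its triple version are symmetric in their factors.

\begin{proposition}\label{p_suff}
If $\cl S$ or $\cl T$ is a C*-system, then $(\cl S\otc\cl T)\otc\cl R={\rm c}(\cl S,\cl T,\cl R)$ for every operator system $\cl R$.
\end{proposition}

\begin{proof}
We may assume that $\cl A:=\cl T^{\dd\dd}$ is a C*-algebra. Let $\Theta\colon\cl S\otc\cl T\to\cl B(H)$ be u.c.p., let $\cl N$ be the commutant of its range, and let $\psi\colon\cl R\to\cl N$ be u.c.p. We show that $\Theta\cdot\psi$ is a compression of the product of a commuting triple.

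Extend each map $\Theta(s\ot\cdot)$ weak* continuously to $\cl A$; the values still commute with $\cl N$. For $(s_{ij})\in M_m(\cl S)^+$, the map $t\mapsto(\Theta(s_{ij}\ot t))_{i,j}$ is c.p., and so is its extension. Hence the extended map $\Theta$ is u.c.p. on $\cl S\omax\cl A$. Define
\[
\theta\colon\cl A^*\times\cl S\times\cl A\to\cl B(H);\ (b^*,s,a)\mapsto\Theta(s\ot b^*a).
\]
For $s\in M_m(\cl S)^+$ and $x\in M_{m,n}(\cl A)$, the matrix $\theta(x^*,s,x)$ is obtained by applying $\Theta$ to the positive matrix $s\ot(x_{ki}^*x_{lj})_{(k,i),(l,j)}$ and conjugating by a scalar matrix. Thus $\theta$ is completely positive. Applying this to $\left(\begin{smallmatrix}1&s\\s^*&1\end{smallmatrix}\right)$ and $y\oplus x$, for contractive matrices $s,x,y$, shows that $\theta$ is completely contractive.

By Theorem \ref{t_ekt}, we can write $\Theta(s\ot b^*a)=\gamma(b)^*\phi(s)\gamma(a)$, where $\phi\colon\cl S\to\cl B(K)$ is u.c.p. and $\gamma(\cl A)H$ has dense span in $K$. For $a\in\cl A$ and $y\in\cl N$ put
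\[
\pi(a)\gamma(b)\xi:=\gamma(ab)\xi\quad\text{and}\quad\rho(y)\gamma(b)\xi:=\gamma(b)y\xi.
\]
When $a$ and $y$ are unitary, these assignments preserve all the numbers $\sca{\phi(s)\gamma(b)\xi,\gamma(b')\xi'}$. So they define unitaries on $K$ that commute with $\phi(\cl S)$. By linearity, $\pi$ and $\rho$ are well-defined unital $*$-representations that commute with $\phi$ and with each other. For the isometry $V:=\gamma(1)$ we have
\[
V^*\phi(s)\pi(t)\rho(\psi(r))V=\Theta(s\ot t)\psi(r),
\]
as required.
\end{proof}

For the converse we use the subsystem $\cl Z$ of Lemma \ref{l_shrink} once more, now for the inclusion ${\rm C}^*_r(\bb F_2)\subseteq\cl B(\ell^2(\bb F_2))$.

\begin{proposition}\label{p_nec}
Let $\cl A:={\rm C}^*(\varrho(\bb F_2))$. If $(\cl T\otc\cl Z)\otc\cl A={\rm c}(\cl T,\cl Z,\cl A)$ for every operator system $\cl Z$, then $\cl T$ is a C*-system.
\end{proposition}

\begin{proof}
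Let $\cl C$ be the universal C*-algebra of $\cl T$ \cite{kw}. We first show that every u.c.p. map $\phi$ from $\cl T$ into an operator subsystem $\cl W\subseteq M_k$ extends to a u.c.p. map $\cl C\to\cl W$.

Put $[x,y]:=k^{-1}\sum_{i,j}x_{ij}y_{ij}$; this pairing defines a state on $M_k\ot M_k$. Let $\cl J$ be the annihilator of $\cl W$, let $H:=\ell^2(\bb F_2)$, and consider the operator system
\[
\cl Z:=M_k\odot{\rm C}^*_r(\bb F_2)+\cl J\odot\cl B(H)\subseteq M_k(\cl B(H)).
\]
The map $t\ot x\ot y\mapsto[\phi(t),x]y$ is u.c.p. on $\cl T\omin M_k(\cl B(H))$. It restricts to a u.c.p. map $\Theta\colon\cl T\otc\cl Z\to{\rm C}^*_r(\bb F_2)$, whose range commutes with $\cl A$. By hypothesis, there are a commuting triple $(\phi_1,\phi_2,\phi_3)$ and a unit vector $\xi$ such that
\[
\sca{\Theta(t\ot z)a\delta_e,\delta_e}=\sca{\phi_1(t)\phi_2(z)\phi_3(a)\xi,\xi}.
\]
Extend $\phi_1$ to a $*$-representation $\pi$ of $\cl C$. For $c\in\cl C$, define a functional on $\cl Z\omax\cl A$ by $F_c(z\ot a):=\sca{\pi(c)\phi_2(z)\phi_3(a)\xi,\xi}$. If $c\geq0$, then $0\leq F_c\leq\|c\|F_1$. The map
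\[
\widetilde\phi\colon\cl C\to M_k;\ c\mapsto k\big(F_c(E_{ij}\ot1\ot1)\big)_{i,j}
\]
is c.p. and extends $\phi$. To see that its range lies in $\cl W$, we must show that $F_c(j\ot1\ot1)=0$ for $j\in\cl J$ and $c\geq0$.

Fix $g\in\bb F_2$, and put $w_1:=1$ and $w_2:=1\ot\lambda(g)\ot\varrho(g)$. Since $\cl Z$ is a ${\rm C}^*_r(\bb F_2)$-bimodule, the map $y\mapsto(w_i^*yw_l)_{i,l}$ from $\cl Z\omax\cl A$ to $M_2(\cl Z\omax\cl A)$ is a compression of a tensor product of two c.p. maps. Hence $\Xi(y):=(F_c(w_i^*yw_l))_{i,l}$ defines a positive map into $M_2$. For $\zeta:=(1,-1)$ we have
\[
0\leq\sca{\Xi(1)\zeta,\zeta}=F_c(2-w_2-w_2^*)\leq\|c\|F_1(2-w_2-w_2^*)=0,
\]
because $\lambda(g)\varrho(g)\delta_e=\delta_e$. So $\Xi(y)\zeta=0=\Xi(y)^*\zeta$ for all $y$, and consequently $F_c(w_2^*yw_2)=F_c(y)$. It follows that $Q\mapsto F_c(j\ot Q\ot1)$ is a bounded translation invariant functional on $\ell^\infty(\bb F_2)\subseteq\cl B(H)$. As $\bb F_2$ is not amenable, this functional is zero. The extension property follows.

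Now represent $\cl C$ universally, so that $\cl T^{\dd\dd}$ is the closure of $\cl T$ in the weak operator topology. For each finite rank projection $P$, extend $t\mapsto PtP$ to a u.c.p. map $\Gamma_P\colon\cl C\to P\cl TP$. Let $\Gamma$ be a point-weak* cluster point of $(\Gamma_P)_P$. Then $\Gamma$ is u.c.p. and fixes $\cl T$. A weak operator continuous functional $\ell$ satisfies $\ell=\ell(P\cdot P)$ for all large $P$. If it vanishes on $\cl T$, then it vanishes on $\Gamma_P(\cl C)$ for such $P$, and so on $\Gamma(\cl C)$. Thus $\Gamma(\cl C)\subseteq\cl T^{\dd\dd}$, and the normal extension of $\Gamma$ is a u.c.p. projection from $\cl C^{\dd\dd}$ onto $\cl T^{\dd\dd}$. By the Choi--Effros Theorem \cite{ce}, the range of such a projection is unitally completely order isomorphic to a C*-algebra.
\end{proof}

\subsection{Middle and outer factors}

\begin{theorem}\label{t_middle}
For an operator system $\cl T$, the following are equivalent:
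\begin{enumerate}
\item identity (\ref{eq_ass}) holds for all $\cl S$ and $\cl R$;
\item $\cl T$ is a C*-system.
\end{enumerate}
\end{theorem}

\begin{proof}
\noindent[(ii)$\Rightarrow$(i)]. By Proposition \ref{p_suff}, both sides of (\ref{eq_ass}) equal ${\rm c}(\cl S,\cl T,\cl R)$.

\smallskip\noindent
[(i)$\Rightarrow$(ii)]. Let $\cl A$ be as in Proposition \ref{p_nec}. Since $\cl A$ is a C*-system, for every $\cl Z$ we have
\[
(\cl Z\otc\cl T)\otc\cl A=\cl Z\otc(\cl T\otc\cl A)={\rm c}(\cl Z,\cl T,\cl A)
\]
by Proposition \ref{p_suff}. Now apply Proposition \ref{p_nec}.
\end{proof}

An operator system $\cl R$ is \emph{nuclear} if $\cl S\omin\cl R=\cl S\omax\cl R$ for all $\cl S$. This holds if and only if $\cl R^{\dd\dd}$ is unitally completely order isomorphic to an injective von Neumann algebra \cite{kir,hp}. We will also use Haagerup's criterion \cite[Theorem 2.1]{haa}: a von Neumann algebra $\cl N$ is injective if, for every $n$, each complete contraction $\ell^\infty_n\to\cl N$ is the $(1,2)$-entry of a c.p. map $\ell^\infty_n\to M_2(\cl N)$ with contractive diagonal entries.

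\begin{theorem}\label{t_outer}
For an operator system $\cl R$, the following are equivalent:
\begin{enumerate}
\item identity (\ref{eq_ass}) holds for all $\cl S$ and $\cl T$;
\item $\cl R$ is nuclear.
\end{enumerate}
\end{theorem}

\begin{proof}
\noindent[(ii)$\Rightarrow$(i)]. Since $\cl R$ is a C*-system, the right hand side of (\ref{eq_ass}) is ${\rm c}(\cl S,\cl T,\cl R)$. The left hand side is $(\cl S\otc\cl T)\omin\cl R$. Its cones are determined by the maps $(\phi_1\cdot\phi_2)\ot\phi_3$, where $\phi_1$ and $\phi_2$ commute. These are products of commuting triples, so the left hand side is ${\rm c}(\cl S,\cl T,\cl R)$ as well.

\smallskip\noindent
[(i)$\Rightarrow$(ii)]. With $\cl A$ as in Proposition \ref{p_nec}, for every $\cl Z$ we have
\[
\cl A\otc(\cl Z\otc\cl R)=(\cl A\otc\cl Z)\otc\cl R={\rm c}(\cl A,\cl Z,\cl R).
\]
Thus $\cl R$ is a C*-system. By (i) and Proposition \ref{p_suff},
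\begin{equation}\label{eq_pn}
(\cl P_n\otc\cl P_n)\otc\cl R={\rm c}(\cl P_n,\cl P_n,\cl R),\quad n\in\bb N.
\end{equation}
The C*-algebra $\cl M:=\cl R^{\dd\dd}$ is a dual space, so we may realise it as a von Neumann algebra on some $H$. It suffices to show that $\cl M'$ is injective.

Let $u\colon\ell^\infty_n\to\cl M'$ be a complete contraction, and let $\Theta_u$ be as in Lemma \ref{l_corner}. By (\ref{eq_pn}), there are a commuting triple $(\phi_1,\phi_2,\phi_3)$ on some $K$ and an isometry $V=(V_1,V_2)\colon H\oplus H\to K$ such that
\[
\Theta_u(s\ot t)(I_2\ot r)=V^*\phi_1(s)\phi_2(t)\phi_3(r)V.
\]
Let $\cl D$ be the C*-algebra generated by the ranges of $\phi_1$ and $\phi_2$. Extend $\phi_3$ to a normal u.c.p. map $\cl M\to\cl D'$. Then $V^*\phi_3(m)V=I_2\ot m$ for all $m\in\cl M$. If $m$ is unitary, this forces $\phi_3(m)V=V(I_2\ot m)$, as $\phi_3(m)$ is a contraction; by linearity the same holds for every $m$. Hence $V^*\cl DV\subseteq M_2(\cl M')$.

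Put $a_i:=\phi_1(v_i)$ and $b_i:=\phi_2(v_i)$, so that $\sum_ia_ia_i^*\leq I$, $\sum_ib_ib_i^*\leq I$ and $u(\delta_i)=V_1^*a_ib_i^*V_2$. The assignment
\[
\delta_i\mapsto\begin{pmatrix}V_1^*a_ia_i^*V_1&V_1^*a_ib_i^*V_2\\V_2^*b_ia_i^*V_1&V_2^*b_ib_i^*V_2\end{pmatrix}\in M_2(\cl M')^+
\]
defines a c.p. map with contractive diagonal entries and $(1,2)$-entry $u$. By Haagerup's criterion, $\cl M'$ is injective.
\end{proof}

\end{document}
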